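# Polylogarithmic-Competitive Online Balanced Graph Partitioning for Arbitrary Demands

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online balanced graph partitioning, $n=k\ell$ vertices are kept on $\ell$ servers of capacity $k$, and one pays for requests between servers and for migrations. Polylogarithmic competitive ratios were known only for restricted inputs, such as ring demands. We obtain them for arbitrary request sequences. The ratio is $O(\varepsilon^{-2}\log^6(k/\varepsilon))$ with capacity $(2+\varepsilon)k$, and $O_\varepsilon(\log^8 n)$ with capacity $(1+\varepsilon)k$. Extra capacity is necessary in general: without it, we prove a polynomial lower bound for randomized algorithms, and an upper bound of $O(n\log n)$.

## 1. Introduction

A set $V$ of $n=k\ell$ vertices, $k,\ell\ge2$, starts with $k$ vertices on each of $\ell$ servers. Requests $\{u,v\}$ arrive online. A request costs 1 if $u$ and $v$ are on different servers. After serving it, the algorithm may migrate vertices at cost 1 each.

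OPT is the cost of the best offline solution with capacity $k$. It has the same initial placement and may migrate between requests, or before the first. The adversary is oblivious. An algorithm is *strictly $C$-competitive* if its expected cost is always at most $C\cdot\mathrm{OPT}$.

### Previous work

Avin et al. [1] introduced the problem and proved an $\Omega(k)$ lower bound for deterministic algorithms, even with extra capacity. To my knowledge, the best previous upper bounds for arbitrary requests, with or without randomization, are the following (for fixed $\varepsilon$).

| Online capacity | Previous ratio | This paper |
|---|---|---|
| $(2+\varepsilon)k$ | $O(k\log k)$ [1] | $O(\log^6k)$ |
| $(1+\varepsilon)k$ | $O(n\log k)$ [2] | $O(\log^8n)$ |
| $k$ | $O(n^2)$ [1]; $\tilde O(n^{7/4})$ for $\ell=2$ [3] | $O(n\log n)$ |

Polylogarithmic ratios were known for restricted inputs:

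- Henzinger, Neumann, Räcke and Schmid [4] treat requests that are all consistent with one balanced partition. They also prove the best previous randomized lower bound, $\Omega(\log n)$, which holds with capacity $(1+\varepsilon)k$ for small fixed $\varepsilon$.
- Räcke, Schmid and Zabrodin [5] obtain $O(\varepsilon^{-1}\log^3k)$ for ring demands with capacity $(2+\varepsilon)k$.
- Basiak, Bienkowski, Even and Tatarczuk [6] obtain $O(\varepsilon^{-3}\log^2n)$ for ring demands, $\ell=2$ and capacity $(3/2+\varepsilon)k$.

Both [4] and [5] ask whether a polylogarithmic ratio is possible for general demands. We answer this question.

### Results

**Theorem 1.** For every $\varepsilon\in(0,1]$ there is a strictly $O(\varepsilon^{-2}\log^6(k/\varepsilon))$-competitive randomized algorithm with capacity $(2+\varepsilon)k$.

**Theorem 2.** For every fixed $\varepsilon>0$ there is a strictly $O_\varepsilon(\log^8n)$-competitive randomized algorithm with capacity $(1+\varepsilon)k$. This includes online bisection, $\ell=2$.

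**Theorem 3.** Suppose the online capacity is $k$.

- (a) There is a strictly $O(n\log n)$-competitive randomized algorithm.
- (b) There is a constant $C$ such that, for large even $\ell$ and $k\ge C\ell^{18}$, every randomized algorithm has ratio $\Omega(\ell)$, even if an additive constant is allowed. For $k=\lceil C\ell^{18}\rceil$ this is $\Omega(n^{1/19})$.

The upper bounds also hold if a migration costs $\alpha\ge1$. Pass each request to the algorithm independently with probability $1/\alpha$, which scales the expected service costs of both the algorithm and the offline solution by $1/\alpha$.

The algorithm of Theorem 1 handles a request with $\mathrm{poly}(n,1/\varepsilon)$ convex programs and eigendecompositions of polynomial size. We treat these as exact and do not analyze bit complexity. We make no efficiency claim for Theorems 2 and 3(a).

### Method

The algorithm keeps a semidefinite *forecast* of which pairs the offline solution keeps together. The forecast defines a metric in which sets of small diameter have little more than $k$ vertices. We maintain a random low-diameter partition of this changing metric.

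Following every fluctuation of the metric would cost too much, so Section 2 follows it with $\ell_1$ friction. The cost is then a linear term plus a term *quadratic* in the change of the metric. The key step is a bound on transitive flows (Lemma 5). Section 3 pays for the quadratic term with a matrix entropy, and chooses forecasts so that the linear term can be charged to the true optimum.

Several ingredients are borrowed:

- spreading constraints [7];
- matrix entropy for predicting pairwise relations [8];
- correlated sampling [9];
- the convex clustering penalty [10];
- defensive forecasting, in the form of expected variational inequalities [11, 12].

A forecast can be thought of as a posterior on the offline solution. See [13] for that viewpoint in other online problems.

### Conventions

Throughout, $Z\ge 2k$ is an integer larger than a sufficiently large absolute constant, and $p=\ln Z$. We use twice that, for $x,y>0$,
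$$x\ln(x/y)-x+y\ \ge\ (\sqrt x-\sqrt y)^2. \tag{1}$$
This follows from $\ln(x/y)\ge2(1-\sqrt{y/x})$.

## 2. Following a changing metric

A metric on $V$ is *admissible* if every closed ball of radius $1/2$ has at most $Z$ points. Fix $\delta\in[1/Z,1/2]$. A *slice* is a pair $(c,j)$ with $c\in V$ and $j$ an integer in $[10,2p]$. Its weight is $\omega_j=e^j/Z^2\in[8/Z^2,1]$.

**Proposition 4 (tracker).** There is a deterministic procedure that receives admissible metrics one at a time, starting with a vertex-transitive metric $\rho_0$. After receiving $\rho$, it holds a function $y_{cj}:V\to[0,1]$ for each slice, and an affine function $\Psi$ on symmetric $V\times V$ matrices with zero diagonal. Write $Y_v=(\omega_jy_{cj}(v))_{c,j}$. For some $B_\delta=O(p^3/\delta)$:

- **(a)** If $y_{cj}(v)>0$, then $\rho_{cv}\le\delta/2$. For each $v$, the slices with $y_{cj}(v)=1$ have total weight $\Omega(1)$.
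- **(b)** $\|Y_u-Y_v\|_1\le O(p/\delta)\,\rho_{uv}$.
- **(c)** If $\nu\ge0$ and $|\rho^1_{uv}-\rho^2_{uv}|\le\nu_u+\nu_v$ for all $u,v$, then $|\Psi(\rho^1)-\Psi(\rho^2)|\le B_\delta\sum_v\nu_v$.
- **(d)** Let $\rho'$ be the next metric, and let primes denote the next state. If $\mu\ge0$ and $(\sqrt{\rho'_{uv}}-\sqrt{\rho_{uv}})^2\le\mu_u+\mu_v$ for all $u,v$, then
$$\sum_v\|Y'_v-Y_v\|_1+\Psi'(\rho')\le\Psi(\rho')+B_\delta\sum_v\mu_v .$$
- **(e)** If the current metric $\rho$ is isometric to $\rho_0$, then $\Psi(\rho)\ge\Psi_0(\rho_0)$, where $\Psi_0$ is the initial function.

Sections 2.1–2.3 prove the proposition. Put $\beta=Z^{-2}$, $\Lambda=6p/\delta$ and $\lambda=2\Lambda\rho$. "Lipschitz" means 1-Lipschitz with respect to $\lambda$.

### 2.1 A coarse cover

We maintain a symmetric matrix $q\ge0$ with row sums $r_v$. Define
$$J(q,\rho)=\sum_{u,v\in V}\big[(q_{uv}+\beta)\ln(q_{uv}+\beta)-q_{uv}+\Lambda\rho_{uv}q_{uv}\big]+2p\sum_v(r_v\ln r_v-r_v).$$
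Initially $q$ minimizes $J(\cdot,\rho_0)$. On receiving $\rho'$, we choose $q'$ to minimize $J(q',\rho')+\|q'-q\|_1$, where the norm is entrywise. Thus
$$\|q'-q\|_1+J(q',\rho')\le J(q,\rho'). \tag{2}$$

In every state $r_v>0$, since $r\ln r$ has derivative $-\infty$ at 0. With $a_v=p\ln r_v$, first-order optimality gives
$$\ln(q_{uv}+\beta)+\Lambda\rho_{uv}+a_u+a_v\ \ \begin{cases}\ge-1&\text{always},\\ \le1&\text{if }q_{uv}>0.\end{cases} \tag{3}$$

We draw three consequences.

*Locality.* If $r_v<1$, then (3) with $u=v$ gives $2a_v\ge-1-\ln2$. So $a_v\ge-1$ always. If $q_{uv}>0$, then (3) gives $\Lambda\rho_{uv}\le3+2p\le 3p$, so $\rho_{uv}\le\delta/2$. Each row therefore has at most $Z$ nonzero entries.

*Row sums.* By (3), each entry of row $v$ is at most $e^{2-a_v}$. Hence $(p+1)\ln r_v\le p+2$, and $r_v\in[e^{-1},e^2]$.

*Approximate smoothness.* If $q_{uc}>0$, then (3) and the triangle inequality give
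$$q_{uc}+\beta\le e^{2+\Lambda\rho_{uv}+a_v-a_u}(q_{vc}+\beta). \tag{4}$$
Summing over these $c$ gives $e^{-1}\le e^{2+\Lambda\rho_{uv}+a_v-a_u}(e^2+1)$. By symmetry, $|a_u-a_v|\le\Lambda\rho_{uv}+6$.

Let $h_c(v)=\ln(1+q_{vc}/\beta)$. Then $h_c(u)-h_c(v)\le\lambda_{uv}+8$. This follows from (4) when $q_{uc}>0$ and is trivial otherwise. So the Lipschitz function $\underline h_c(v)=\min_u(h_c(u)+\lambda_{uv})$ satisfies
$$\underline h_c\le h_c\le\underline h_c+8. \tag{5}$$

Write $\operatorname{clip}(x)=\min(1,\max(0,x))$. Slice $(c,j)$ has *target* $g_{cj}=\operatorname{clip}(h_c-j)$ and *zone* $U_{cj}=\{v:h_c(v)>j-9\}$. The zone lies in the support of row $c$, so $|U_{cj}|\le Z$. Summing geometric series gives, for each $v$,
$$\sum_{(c,j):\,v\in U_{cj}}\omega_j\le2e^9(r_v+Z\beta)=O(1). \tag{6}$$
Since $\omega_j\le\beta e^x$ for $x\in[j,j+1]$, we also have
$$\sum_{c,j}\omega_j\|g'_{cj}-g_{cj}\|_1\le\sum_{c,v}\Big|\int_{h_c(v)}^{h'_c(v)}\beta e^x\,dx\Big|=\|q'-q\|_1. \tag{7}$$

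### 2.2 Smoothing a slice

Fix a slice and drop its indices. Let $\varphi(s)=(e^{p(s-1)}-1)/Z$ for $s\ge1$, and $\varphi(s)=0$ for $s<1$. Let $\Phi(s)=\int_0^s\varphi$. Initially $y=g$. On receiving $\rho'$, we first update $q$, and then choose $y'\in\mathbb R^V$ to minimize the convex function
$$\sum_{\{u,v\}}\lambda'_{uv}\Phi\Big(\frac{|y'_u-y'_v|}{\lambda'_{uv}}\Big)+2\|y'-g'\|_1+\|y'-y\|_1 .$$

For $u\neq v$ define the *flow* $f_{uv}=\varphi((y_u-y_v)/\lambda_{uv})$, and let $\operatorname{div}(v)=\sum_u(f_{vu}-f_{uv})$. First-order optimality says
$$\operatorname{div}'=-2\xi-\zeta, \tag{8}$$
where $\xi$ and $\zeta$ are subgradients of $\|\cdot\|_1$ at $y'-g'$ and at $y'-y$, respectively.

In the initial state, strict convexity and vertex-transitivity make $a_v$ constant. Exact optimality then gives $h_c(v)=(\text{const}-\Lambda\rho_{cv})_+$. So $y=g$ is Lipschitz and there is no flow.

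Hence in every state $|\operatorname{div}(v)|\le3$. Moreover, $\operatorname{div}(v)\le-1$ if $y_v>g_v$, and $\operatorname{div}(v)\ge1$ if $y_v<g_v$.

**A maximum principle.** If $b$ is Lipschitz and $g\le b$, then $y\le b$. To see this, suppose $y-b$ has a positive maximum at $v$. Then $y_u-y_v\le b_u-b_v\le\lambda_{uv}$ for all $u$, so no flow enters $v$. But $y_v>g_v$ forces $\operatorname{div}(v)\le-1$, a contradiction. Symmetrically, $g\ge b$ implies $y\ge b$. By (5),
$$\operatorname{clip}(\underline h_c-j)\le y\le\operatorname{clip}(\underline h_c+8-j).$$

In particular, $y$ takes values in $[0,1]$, vanishes outside the zone, and equals 1 where $h_c\ge j+9$. If $f_{uv}>0$, then $y_u>0$ and $\lambda_{uv}<1$. This gives $\underline h_c(u)>j-8$ and $\underline h_c(v)>j-9$, so all flow stays within the zone.

**Proof of (a).** The first assertion follows from locality. For the second, each $c$ with $h_c(v)\ge19$ gives a slice with $j=\lfloor h_c(v)\rfloor-9$; here $j\le 2p$ because $h_c\le2p+3$. This slice has $y_{cj}(v)=1$ and $\omega_j\ge e^{-10}q_{vc}$. The remaining $c$ contribute at most $e^{19}/Z$ to $r_v\ge e^{-1}$.

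Bounded divergence alone would allow a large flow to pass through one vertex. The triangle inequality prevents this.

**Lemma 5.** For every $v$ and $\theta>0$, at most $6/\theta$ of the flows entering or leaving $v$ have value at least $\theta$.

*Proof.* Flow goes only from higher to lower values of $y$. It is also transitive: $f_{uw}\ge\min(f_{uv},f_{vw})$. Indeed, when both flows on the right are positive,
$$\frac{y_u-y_w}{\lambda_{uw}}\ge\frac{(y_u-y_v)+(y_v-y_w)}{\lambda_{uv}+\lambda_{vw}}\ge\min\Big(\frac{y_u-y_v}{\lambda_{uv}},\frac{y_v-y_w}{\lambda_{vw}}\Big).$$

Let $N^-=\{u:f_{uv}\ge\theta\}$ and $N^+=\{w:f_{vw}\ge\theta\}$. Put $F^-=\sum_{u\notin N^-}f_{uv}$ and $F^+=\sum_{w\notin N^+}f_{vw}$. Let $u^*$ be a highest vertex of $N^-\cup\{v\}$. We claim
$$\operatorname{div}(u^*)\ge\theta|N^+|+F^+-F^-.$$

This is immediate if $N^-$ is empty. Otherwise, transitivity shows that the outflow of $u^*$ is at least $\sum_w\min(\theta,f_{vw})=\theta|N^+|+F^+$.

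Any $x$ with $f_{xu^*}>0$ is higher than $u^*$, so $x\notin N^-\cup\{v\}$. Then $\theta>f_{xv}\ge\min(f_{xu^*},\theta)$, which gives $f_{xu^*}\le f_{xv}$. Thus the inflow of $u^*$ is at most $F^-$, proving the claim.

Symmetrically, a lowest vertex $w^*$ of $N^+\cup\{v\}$ has $-\operatorname{div}(w^*)\ge\theta|N^-|+F^--F^+$. Adding the two inequalities gives $\theta(|N^-|+|N^+|)\le6$. ∎

So the $i$-th largest flow at $v$ is at most $6/i$. At most $Z$ flows at $v$ are nonzero, and therefore
$$\sum_u(f_{uv}+f_{vu})\le12p. \tag{9}$$

Let $s(f)=1+\ln(1+Zf)/p$, the inverse of $\varphi$ on $[1,\infty)$. Every flow is at most 6, so $s(f_{uv})\le3$ and $|y_u-y_v|\le3\lambda_{uv}$. Together with (6), this proves **(b)**.

### 2.3 The potential

Let $\Phi^*(f)=\int_0^fs(x)\,dx$, so $0\le\Phi^*(f)\le3f$ for $f\in[0,6]$. For an unordered pair $\{u,v\}$, abbreviate $\Delta=|y_u-y_v|$ and $f=f_{uv}+f_{vu}$. Young's equality gives $\lambda\Phi(\Delta/\lambda)=f\Delta-\lambda\Phi^*(f)$.

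Keeping the state fixed, define affine functions of a variable matrix $\tilde\rho$:
$$\Psi_{cj}(\tilde\rho)=2\|y-g\|_1+\sum_{\text{pairs}}\big(f\Delta-2\Lambda\tilde\rho\,\Phi^*(f)\big),\qquad \Psi(\tilde\rho)=2J(q,\tilde\rho)+\sum_{c,j}\omega_j\Psi_{cj}(\tilde\rho).$$

By (6), (9) and $r_v\le e^2$, the absolute coefficients of the pairs containing any one vertex sum to $O(p\Lambda)$. This proves **(c)**.

At the current metric, Young's equality gives $\Psi_{cj}(\rho)\ge0$, with equality in the initial state. The initial $q$ minimizes $J(\cdot,\rho_0)$, and this minimum is invariant under isometries. This proves **(e)**.

**Proof of (d).** Fix a slice and take the inner product of (8) with $y-y'$:
$$\|y'-y\|_1+2\|y'-g'\|_1-2\|y-g'\|_1\le\langle\operatorname{div}',y-y'\rangle\le\sum_{\text{pairs}}f'(\Delta-\Delta').$$
Rearranging gives
$$\|y'-y\|_1+\Psi'_{cj}(\rho')\le\Psi_{cj}(\rho')+2\|g'-g\|_1+\sum_{\text{pairs}}R, \tag{10}$$
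where $R=(f'-f)\Delta-\lambda'\big(\Phi^*(f')-\Phi^*(f)\big)$.

Consider one pair. Put $s=s(f)\le3$, $F=f+1/Z$, $F'=f'+1/Z$ and $m=\sqrt\lambda-\sqrt{\lambda'}$. If $f>0$ then $\Delta=s\lambda$. If $f=0$ then $\Delta\le s\lambda$ and $f'\ge f$. In both cases $(f'-f)\Delta\le s\lambda(F'-F)$. By (1),
$$\Phi^*(f')-\Phi^*(f)-s(F'-F)=\frac{F'\ln(F'/F)-F'+F}{p}\ge\frac{(\sqrt{F'}-\sqrt F)^2}{p}.$$
Now use $\lambda-\lambda'=m^2+2m\sqrt{\lambda'}$ and the inequality $2ab-a^2/p\le pb^2$:
$$\begin{aligned}R&\le s(F'-F)\big(m^2+2m\sqrt{\lambda'}\big)-\lambda'(\sqrt{F'}-\sqrt F)^2/p\\&\le s(F'-F)m^2+ps^2m^2(\sqrt{F'}+\sqrt F)^2\ \le\ 21p\,(F+F')\,m^2 .\end{aligned}$$

We have $m^2\le2\Lambda(\mu_u+\mu_v)$, and $R=0$ unless $f+f'>0$. A vertex lies in at most $2Z$ pairs with $f+f'>0$. By (9), the sum of $F+F'$ over these pairs is at most $24p+4$. Hence
$$\sum_{\text{pairs}}R\le O(p^2\Lambda)\sum_{v\in U_{cj}\cup U'_{cj}}\mu_v .$$
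Multiply (10) by $\omega_j$, sum over slices, and add twice (2). By (6) and (7), the result is (d). This proves Proposition 4. ∎

### 2.4 Rounding

**Lemma 6.** Using randomness drawn once in advance, each state of the tracker can be turned into a labeling of $V$ with these properties.

1. Vertices with equal labels have $\rho$-distance at most $\delta$.
2. Vertices $u,v$ have different labels with probability $O(\|Y_u-Y_v\|_1)$. The probability is zero if $\|Y_u-Y_v\|_1\le Z^{-3}$.
3. Between two states, the expected number of label changes is $O(\sum_v\|Y'_v-Y_v\|_1)$.

*Proof.* We first make nearly equal values exactly equal. Let $\gamma=1/(16Z)$. For $y\in\mathbb R^{4Z}$, let $z$ minimize $\frac12\|z-y\|_2^2+\gamma\sum_{u<w}|z_u-z_w|$. Then
$$y_u-z_u=\gamma\sum_wt_{uw},$$
where $t$ is antisymmetric, $|t_{uw}|\le1$, and $t_{uw}=1$ whenever $z_u>z_w$. This has three consequences.

- $\|z-y\|_\infty\le1/4$.
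- If $z_u>z_v$, then $t_{uw}\ge t_{vw}$ for all $w\neq u,v$, and $t_{uv}=-t_{vu}=1$. So $y_u-y_v\ge z_u-z_v+2\gamma$.
- The map $y\mapsto z$ is nonexpansive in $\ell_1$. Given two inputs, let $S=\{u:z_u>z'_u\}$. For $u\in S$ and $w\notin S$ we have $z_u-z_w>z'_u-z'_w$, so $t_{uw}\ge t'_{uw}$. Thus $\sum_S(z-z')\le\sum_S(y-y')$. Add the symmetric inequality.

For each slice, pad the at most $Z$ nonzero values of $y_{cj}$ with zeros to length $4Z$, and apply this map. All zero coordinates receive a common value $z_0$. Put $\hat y(v)=z_v-z_0$ on the support and $\hat y(v)=0$ elsewhere. Then
$$(y-\tfrac12)_+\le\hat y\le y,\qquad|\hat y(u)-\hat y(v)|\le(|y(u)-y(v)|-2\gamma)_+ .$$
Two inputs can be padded so that they share at least $2Z$ zero coordinates. These coordinates pay for the shift by $z_0$, so $\|\hat y-\hat y'\|_1\le\|z-z'\|_1\le\|y-y'\|_1$.

Let $\hat Y_v=(\omega_j\hat y_{cj}(v))_{c,j}$. By (a), $\|\hat Y_v\|_1=\Omega(1)$. If $\|Y_u-Y_v\|_1\le Z^{-3}$, then $\hat Y_u=\hat Y_v$, because $Z^{-3}/\omega_j\le2\gamma$.

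Draw an infinite sequence of independent pairs $(a,\theta)$, with $a$ a uniform slice and $\theta$ uniform in $[0,1]$. Label $v$ with the slice $a$ of the first pair satisfying $\theta<\hat Y_v(a)$. Two vectors $x,x'$ receive different labels with probability at most $\|x-x'\|_1/\|\max(x,x')\|_1$, as one sees from the first pair accepted by either. This gives 2 and 3. Property 1 follows from (a). ∎

## 3. Forecasting the optimum

Let $\mathcal R\subset[1/Z,1/2]$ be a set of at most $\log_2Z$ radii.

**Theorem 7.** There is a randomized online procedure that maintains a pseudometric $d\le1$ on $V$ and a $\delta$-labeling for each $\delta\in\mathcal R$, with these properties.

1. For every $v$, $\sum_u(1-d(u,v))\le k$. Initially $d$ is the 0/1 pseudometric of the initial placement.
2. Vertices with equal $\delta$-labels have $d\le\delta$. Hence each label class has at most $k/(1-\delta)$ vertices.
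3. Let $\mathrm{cost}_\delta$ count the $\delta$-label changes and the requests whose endpoints have different $\delta$-labels on arrival. Then $\mathbb E\sum_\delta\delta\,\mathrm{cost}_\delta\le O(|\mathcal R|p^6)\,\mathrm{OPT}$.
4. The state changes only in certain *active* steps, whose expected number is $O(Z^5)\,\mathrm{OPT}$.

One may also require that $d$ always be a convex combination of the 0/1 pseudometrics of partitions into $\ell$ sets of size $k$.

### 3.1 What is forecast

Fix an optimal offline solution. For the analysis, give its servers *names*. After each batch of migrations, give a fresh name to every server that has had at least $k$ arrivals since it was last named. Each vertex then holds the name of its server. Each name is held by at most $2k$ vertices over all time, and vertices change names at most $2\,\mathrm{OPT}$ times in total.

Let $L=\lceil5\log_2Z\rceil$, $\tau=2^{-L}$ and $I=V\times\{0,\dots,L\}$. The index $(v,0)$ stands for the current name of $v$. For $i\ge1$, the index $(v,i)$ stands for a *snapshot*: the name of $v$ when the algorithm last refreshed this index. Initially all snapshots are current. The *true matrix* $\Theta\in\{0,1\}^{I\times I}$ records which of these names are equal. The algorithm does not know $\Theta$.

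Let $\mathcal K$ be the set of positive semidefinite matrices $\Gamma\in[0,1]^{I\times I}$ with unit diagonal such that:

- $D(a,b)=1-\Gamma_{ab}$ satisfies the triangle inequality;
- all row sums are at most $2k(L+1)$;
- $\sum_u\Gamma_{(u,0),(v,0)}\le k$ for all $v$.

For the last sentence of Theorem 7, also require that $D$ restricted to level 0 be a convex combination of the stated kind. In both versions, $\mathcal K$ is compact and convex and contains every true matrix. Its elements are called *forecasts*.

Write $\Gamma$ as the Gram matrix of unit vectors $x_{v,i}$. Put $w_{v,1}=x_{v,1}$ and $w_{v,i}=x_{v,i}-x_{v,i-1}$ for $2\le i\le L$. The following are affine functions of $\Gamma$:
$$\begin{aligned}d_\Gamma(u,v)&=D((u,0),(v,0)),&\rho_\Gamma(u,v)&=D((u,L),(v,L))+L\tau\quad(u\ne v),\\ S(\Gamma)&=\sum_{v,i}D((v,i),(v,0)),&K_\Gamma&=\text{the Gram matrix of the }w_{v,i}.\end{aligned}$$

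**Refreshing.** A forecast $\Gamma$ defines a map $\sigma=\sigma_\Gamma:I\to I$. It sends $(v,i)$ to $(v,0)$ if $D((v,i),(v,0))>2^{-i}$, and fixes all other indices. The moved indices are *refreshed*. For any matrix $X$, write $X^\sigma_{ab}=X_{\sigma(a)\sigma(b)}$.

The refreshed forecast $\Gamma'=\Gamma^\sigma$ satisfies $D'((v,i),(v,0))\le2^{-i}$ for all $v,i$. Therefore
$$d_\Gamma\le\rho_{\Gamma'}\le d_\Gamma+(L+2)\tau. \tag{11}$$
A $d_\Gamma$-ball of radius $1/2$ has at most $2k$ points, so $\rho_{\Gamma'}$ is admissible. The row sums of $\Gamma'$ are at most $2k(L+1)^2$. Hence both $K_\Gamma$ and $K_{\Gamma'}$ have operator norm at most $8k(L+1)^2\le Z^2$.

### 3.2 The response to a forecast

The algorithm's state consists of its last refreshed forecast $\Gamma^\circ$ and one tracker for each $\delta\in\mathcal R$. Every tracker last received $\rho_{\Gamma^\circ}$. Initially $\Gamma^\circ$ is the true matrix, which is known at that time. The pseudometric in Theorem 7 is $d=d_{\Gamma^\circ}$, and the labelings come from Lemma 6. Properties 1 and 2 follow from the definition of $\mathcal K$ and (11).

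Let $\Psi=\sum_\delta\delta\Psi^\delta$ and $B=\sum_\delta\delta B_\delta=O(|\mathcal R|p^3)$. Define the entropy
$$H(K)=\operatorname{tr}\eta(K),\qquad\eta(x)=\int_0^x\ln\frac{Z^2+\tau}{s+\tau}\,ds .$$
On $[0,Z^2]$ we have $0\le\eta'\le O(p)$. Let $T(K)=H(K^\circ)+\langle\eta'(K^\circ),K-K^\circ\rangle$ be the tangent of $H$ at $K^\circ=K_{\Gamma^\circ}$. The *potential* of the state is the affine function
$$A(X)=\Psi(\rho_X)+2BL\,T(K_X)+B'S(X),$$
where $B'$ is a sufficiently large constant multiple of $BLp$.

The *response* to $\Gamma\in\mathcal K$ is the state obtained by refreshing $\Gamma$ to $\Gamma'$ and giving $\rho_{\Gamma'}$ to all trackers. Let $A_\Gamma$ be its potential. Let $M_\Gamma=\sum_\delta\delta\sum_v\|Y'^{\,\delta}_v-Y^\delta_v\|_1$ be its movement.

**Lemma 8.** For every $\Gamma\in\mathcal K$, $\ M_\Gamma+A_\Gamma(\Gamma')\le A(\Gamma)$.

*Proof.* Put $Q=T(K_\Gamma)-H(K_\Gamma)$ and $E=S(\Gamma)-S(\Gamma')$. Thus $E$ is the sum of $D((v,i),(v,0))$ over the refreshed indices.

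*Changing the forecast.* Let $(\alpha_i,b_i)$ and $(\alpha_j^\circ,b^\circ_j)$ be orthonormal eigensystems of $K_\Gamma+\tau\,\mathrm{Id}$ and $K^\circ+\tau\,\mathrm{Id}$. Let $X$ and $X^\circ$ be the positive square roots of these matrices. Expanding in the two eigenbases and using (1),
$$Q=\sum_{i,j}\langle b_i,b^\circ_j\rangle^2\Big(\alpha_i\ln\frac{\alpha_i}{\alpha^\circ_j}-\alpha_i+\alpha^\circ_j\Big)\ge\sum_{i,j}\langle b_i,b^\circ_j\rangle^2\big(\sqrt{\alpha_i}-\sqrt{\alpha^\circ_j}\big)^2=\|X-X^\circ\|_F^2 .$$

Let $\mathbf 1_v$ be the indicator of the indices $(v,1),\dots,(v,L)$. Since $\sum_iw_{v,i}=x_{v,L}$, we have $\|X(\mathbf 1_u-\mathbf 1_v)\|_2^2=2\rho_\Gamma(u,v)$. The same holds for $X^\circ$ and $\Gamma^\circ$. With $m_v=\|(X-X^\circ)\mathbf 1_v\|_2$, the triangle inequality gives
$$\Big(\sqrt{\rho_\Gamma(u,v)}-\sqrt{\rho_{\Gamma^\circ}(u,v)}\Big)^2\le m_u^2+m_v^2.$$
The vectors $\mathbf 1_v/\sqrt L$ are orthonormal, so $\sum_vm_v^2\le LQ$.

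*Effect of refreshing on the metric.* Let $\nu_v=D((v,L),(v,0))$ if $(v,L)$ is refreshed, and $\nu_v=0$ otherwise. Then $|\rho_{\Gamma'}(u,v)-\rho_\Gamma(u,v)|\le\nu_u+\nu_v$ and $\sum_v\nu_v\le E$. So Proposition 4(d) applies with $\mu_v=2m_v^2+2\nu_v$. Together with (c), it gives
$$M_\Gamma+\Psi'(\rho_{\Gamma'})\le\Psi(\rho_\Gamma)+2BLQ+3BE. \tag{12}$$

*Effect of refreshing on the entropy.* Since $\eta(0)=0$, we have $H(K_\Gamma)=\operatorname{tr}\eta(\sum ww^{\mathsf T})$. Removing a vector $w$ cannot increase this quantity. Adding a vector $w$ lowers no eigenvalue and raises their sum by $\|w\|_2^2$, so it increases the quantity by $O(p)\|w\|_2^2$.

Refreshing $(v,i)$ affects only $w_{v,i}$ and $w_{v,i+1}$. After all refreshes, their squared norms are at most $6\cdot2^{-i}$ and $3\cdot2^{-i}$. This refresh contributes more than $2^{-i}$ to $E$. Remove all affected old vectors first and then add the new ones, so that all eigenvalues stay in $[0,Z^2]$. We obtain
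$$H(K_{\Gamma'})\le H(K_\Gamma)+O(p)E=T(K_\Gamma)-Q+O(p)E. \tag{13}$$

Add (12), $2BL$ times (13), and the identity $B'S(\Gamma')=B'S(\Gamma)-B'E$. The terms in $Q$ cancel, and the total coefficient of $E$ is nonpositive. ∎

### 3.3 The algorithm

On a request $\{u,v\}$, compute $\chi=\sum_\delta\delta\|Y^\delta_u-Y^\delta_v\|_1$.

If $\chi\le Z^{-4}$, do nothing. By Lemma 6, no labeling separates $u$ and $v$.

Otherwise the step is *active*. By Proposition 4(b) and (11), there is $C_1=O(|\mathcal R|p)$ such that every forecast $\Gamma$ satisfies
$$\chi\le M_\Gamma+C_1\rho_{\Gamma'}(u,v)\le M_\Gamma+C_1d_\Gamma(u,v)+Z^{-4}/4 .$$
For each $\Gamma\in\mathcal K$, define an affine function of $X$:
$$G_\Gamma(X)=\chi+M_\Gamma+2A_\Gamma(X^{\sigma_\Gamma})-2A(X)-C_1d_X(u,v).$$
By Lemma 8, $G_\Gamma(\Gamma)\le Z^{-4}/4$. The diameter of $\mathcal K$ and the norms of all the gradients $\nabla G_\Gamma$ are bounded by some $C_2=\mathrm{poly}(n,Z)$.

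Start from any $\Gamma_1\in\mathcal K$, and let $\Gamma_{j+1}$ be the Euclidean projection of $\Gamma_j+N^{-1/2}\nabla G_{\Gamma_j}$ onto $\mathcal K$. All these trial responses are computed from the same current state. For every $X\in\mathcal K$,
$$\|\Gamma_{j+1}-X\|_F^2\le\|\Gamma_j-X\|_F^2-2N^{-1/2}\big(G_{\Gamma_j}(X)-G_{\Gamma_j}(\Gamma_j)\big)+C_2^2/N .$$
Summing over $j\le N$, for a suitable $N=\mathrm{poly}(n,Z)$, gives
$$\frac1N\sum_{j=1}^NG_{\Gamma_j}(X)\le\frac{Z^{-4}}4+\frac{C_2^2}{\sqrt N}\le\frac\chi2\qquad\text{for all }X\in\mathcal K. \tag{14}$$
The algorithm picks $j\in\{1,\dots,N\}$ uniformly at random and adopts the response to $\Gamma_j$.

### 3.4 Proof of Theorem 7

Condition on the past. The true matrix $\Theta$ is then fixed before $j$ is drawn, and afterwards it becomes $\Theta^{\sigma_{\Gamma_j}}$. Let $M=M_{\Gamma_j}$. Taking $X=\Theta$ in (14) gives
$$\mathbb E\big[\chi/2+M+2\cdot(\text{increase of }A(\Theta))\big]\le C_1d_\Theta(u,v).$$
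Here $d_\Theta(u,v)$ is exactly the offline service cost of the request.

When a vertex changes its name, only a level-0 index of $\Theta$ changes. This leaves $\rho_\Theta$ and $K_\Theta$ unchanged and increases $S(\Theta)$ by at most $L$. So all name changes together increase $A(\Theta)$ by at most $2B'L\cdot\mathrm{OPT}$.

The final value of $A(\Theta)$ is at least its initial value. To see this, apply Lemma 8 to the final state with $\Gamma=\Theta$, which gives $A(\Theta)\ge A_\Theta(\Theta')$. Since $\Theta$ is a 0/1 matrix, refreshing makes every snapshot equal to the current name. Hence $\Theta'$ is the initial true matrix up to a permutation of $V$. Its entropy is the initial entropy, $S(\Theta')=0$, and Proposition 4(e) handles $\Psi$.

Summing over time,
$$\mathbb E\sum_{\text{active steps}}(\chi/2+M)\le(C_1+4B'L)\,\mathrm{OPT}=O(|\mathcal R|p^6)\,\mathrm{OPT}.$$
The states are independent of the rounding randomness, so Lemma 6 gives property 3. Every active step has $\chi>Z^{-4}$, which gives property 4. ∎

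## 4. Capacity $(2+\varepsilon)k$: proof of Theorem 1

Apply Theorem 7 with $\mathcal R=\{\varepsilon/4\}$ and $Z=\Theta(k/\varepsilon)$. Label classes have at most $(1+\varepsilon/3)k$ vertices, and $\mathbb E\,\mathrm{cost}_{\varepsilon/4}=O(p^6/\varepsilon)\,\mathrm{OPT}$.

We keep each label class on a single server, which is true initially. A relabeled vertex moves to the server of its new label. A previously unused label gets an arbitrary server.

Then, while some server has load above $(2+\varepsilon)k$, move one of its classes $C$ to a server of load at most $k$. Such a server exists because the average load is $k$.

Consider the potential $\sum_{\text{servers}}(\text{load}-(2+\varepsilon/3)k)_+$. It starts at zero, and a relabeling raises it by at most 1. Moving $C$ lowers it by at least $\min(|C|,2\varepsilon k/3)\ge\varepsilon|C|/2$. So the total cost is at most $(1+2/\varepsilon)\,\mathrm{cost}_{\varepsilon/4}$. ∎

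## 5. Capacity $(1+\varepsilon)k$: proof of Theorem 2

Clusters of size at most about $k$ need not fit into $\ell$ servers of size about $k$. We refine them at random scales so that they do. Assume that $1/\varepsilon$ is an integer. We achieve capacity $(1+11\varepsilon)k$, which suffices after rescaling $\varepsilon$.

Let $\gamma=\varepsilon^2/4$ and $W=C_\varepsilon\ln n$, where $C_\varepsilon$ is sufficiently large. Let $Z=\Theta_\varepsilon(n)$ be a sufficiently large power of two. Apply the convex-combination version of Theorem 7 with $\mathcal R=\{1/2,1/4,\dots,1/Z\}$.

Call the classes of the $1/2$-labeling *blocks*. Each block has at most $2k$ vertices. For every possible $1/2$-label $a$, draw once an independent uniform $U_a\in[0,1]$. The *signature* of a vertex consists of its $1/2$-label $a$ and its $\delta$-labels for all $\delta$ with $U_a\le4W\delta/\gamma$. The classes of equal signature are called *pieces*.

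A given $\delta$-label enters a signature with probability at most $4W\delta/\gamma$. By Theorem 7, the expected number of signature changes and of requests between different pieces is therefore $O_\varepsilon(\log^8n)\,\mathrm{OPT}$.

### 5.1 The pieces can be packed

**Lemma 9.** Fix $d$ and the labelings. With probability at least $1-n^{-10}$ over the $U_a$, the pieces can be packed into $\ell$ servers of capacity $(1+\varepsilon)k$.

*Proof.* It suffices to pack the *large* pieces, those of size above $\varepsilon k$. The others can then be added one by one to servers of load at most $k$.

Let $P$ be a random balanced partition that separates $u$ and $v$ with probability $d(u,v)$. For a block $C$, round the sizes of its intersections with the parts of $P$ down to multiples of $\gamma k$. Call the nonzero results *slots*, and call their multiset the *type* of $C$ under $P$. The number of types is bounded by some $T$ depending only on $\varepsilon$.

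Let $\pi(C,\theta)$ be the probability that $C$ has type $\theta$, replaced by 0 if it is below $4/(\gamma Z)$. Say that $C$ *fits* $\theta$ if its large pieces can be packed into the slots of $\theta$, each enlarged by a factor $1+\varepsilon$. Write $U_C$ for the random number of the label of $C$.

*Claim: if $\pi=\pi(C,\theta)>0$ and $U_C\le W\pi$, then $C$ fits $\theta$.*

Take $\delta\in\mathcal R$ with $\gamma\pi/4<\delta\le\gamma\pi/2$. The signatures in $C$ include the $\delta$-labels, so all pieces in $C$ have $d$-diameter at most $\gamma\pi/2$. Choose a representative in each piece. The expected number of vertices of $C$ that $P$ separates from their representatives is at most $\gamma k\pi$. So in some outcome of type $\theta$, this number is at most $\gamma k$.

In that outcome, assign each large piece to the part containing its representative. The load assigned to a part exceeds its rounded intersection with $C$ by at most $2\gamma k$. A part that receives a large piece therefore has a slot of size at least $\varepsilon k-2\gamma k\ge\varepsilon k/2$. Its relative excess is at most $4\gamma/\varepsilon=\varepsilon$. This proves the claim.

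Call $\theta$ *common* for $C$ if $W\pi(C,\theta)\ge1$, and *rare* if $0<W\pi(C,\theta)<1$. A block always fits its common types. Group the blocks by their set $F$ of common types.

For $\theta\notin F$, let $N_{F\theta}$ count the blocks of group $F$ for which $\theta$ is rare and is their type under $P$. Its expectation is $m_{F\theta}=\sum_{C\text{ in group }F}\pi(C,\theta)$. Put $R=2T2^T$. By Markov's inequality, with probability at least $1/2$ we have $N_{F\theta}\le Rm_{F\theta}$ for all $F,\theta$. The probability that some block takes a type with $\pi=0$ is at most $4nT/(\gamma Z)<1/2$. Fix an outcome $P$ in which all these inequalities hold and every block's type is common or rare.

For each block $C$, list its rare types in increasing order of $\pi$. Give them consecutive intervals starting from 0, of lengths $W\pi(C,\theta)/T$. The interval of $\theta$ ends at or before $W\pi(C,\theta)<1$. Say that $C$ *selects* $\theta$ if $U_C$ lies in this interval. A block selects at most one type, and by the claim it fits that type.

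Suppose $N_{F\theta}\ge1$. The number of blocks of group $F$ that select $\theta$ is a sum of independent indicators with mean
$$Wm_{F\theta}/T\ge WN_{F\theta}/(TR).$$
By a Chernoff bound and a union bound, with probability at least $1-n^{-10}$ this number is at least $N_{F\theta}$ for all $F,\theta$.

In that event, redistribute the types that occur under $P$ within each group. Give each occurrence of a rare type to a distinct block that selected it. Give the remaining occurrences, which are all common, to the remaining blocks. Every block fits the type it receives. The slots of $P$ fit into $\ell$ servers of capacity $k$, so the large pieces fit with capacity $(1+\varepsilon)k$. ∎

### 5.2 Maintaining a packing

As in [4], we use the sensitivity of integer programs.

**Fact** (Cook, Gerards, Schrijver and Tardos [14]). For every integer matrix $\mathbf A$ there is a constant $c_{\mathbf A}$ with the following property. If $x\ge0$ is integral, $\mathbf Ax=b$, and $\mathbf Ax'=b'$ has a nonnegative integral solution, then it has one with $\|x'-x\|_1\le c_{\mathbf A}\|b'-b\|_1$.

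Keep a *recorded size* $s$ for each signature. Reset it to the true size of the piece whenever the two differ by more than $\kappa=\varepsilon^2k$. The number of resets is at most $2/\kappa$ times the number of signature changes.

The *nominal size* of a piece is $\kappa(\lfloor s/\kappa\rfloor-1)$ if this is at least $\varepsilon k$, and 0 otherwise. It never exceeds the true size. If it is positive, the true size is at most $1+3\varepsilon$ times as large. If it is zero, the true size is at most $4\varepsilon k$.

Call a state *good* if the packing of Lemma 9 exists. In good states we keep every piece on one server and every server's nominal load at most $(1+\varepsilon)k$. The initial placement satisfies this. A step between two good states has three parts.

1. Move each vertex whose signature changed to the server of its new piece. A new piece gets an arbitrary server.

2. Restore the bound on nominal loads. A *configuration* is a multiset of positive nominal sizes with sum at most $(1+\varepsilon)k$. Count the servers of each configuration. Requiring $\ell$ servers in total, and the right number of pieces of each nominal size, gives a system $\mathbf Ax=b$ whose matrix depends only on $\varepsilon$.

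   If $z$ sizes were reset, then $\|b'-b\|_1\le2z$. The new system is feasible because the state is good. By the Fact, it suffices to rearrange the pieces of positive nominal size on $O_\varepsilon(z)$ servers, including those that hold the reset pieces. This costs $O_\varepsilon(zk)$.

3. Pieces of positive nominal size now occupy at most $(1+7\varepsilon)k$ on each server. While some server has load above $(1+11\varepsilon)k$, move one of its pieces of nominal size zero to a server of load at most $k$. Each such move lowers $\sum_{\text{servers}}(\text{load}-(1+7\varepsilon)k)_+$ by its cost. So in total these moves cost no more than parts 1 and 2.

The amortized migration cost is $O_\varepsilon(1)$ per signature change.

In states that are not good, use the placement of an independent background copy of the algorithm of Theorem 3(a). On returning to a good state, repack from scratch. A step that begins or ends in a state that is not good costs at most the background algorithm's cost in that step, plus $n+1$ if the step is active.

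Conditional on everything except the $U_a$, a given step is of this kind with probability at most $2n^{-10}$. By Theorem 7(4), these steps cost $2n^{-10}\cdot O_\varepsilon(n^6)\,\mathrm{OPT}$ in expectation. This proves Theorem 2. ∎

## 6. No extra capacity: proof of Theorem 3

### (a) The upper bound

We use weight sharing among experts, in the style of [15, 16]. For balanced placements $x,x'$ at Hamming distance $j$, let $\kappa(x,x')=\frac14(2n^2)^{-j}$. At most $n^{2j}$ placements lie at distance $j$ from $x$, so $\sum_{x'}\kappa(x,x')\le1/2$.

Let $w_0$ be the unit mass on the initial placement. On request $t$, set
$$w_t(x')=w_{t-1}(x')\,\mathbf 1[x'\text{ does not cut the request}]+\sum_{x\text{ cuts the request}}w_{t-1}(x)\,\kappa(x,x').$$
Let $W_t$ be the total weight and $\mu_t=w_t/W_t$. Let $h_t$ be the $\mu_{t-1}$-probability that request $t$ is cut. Then $W_t\le(1-h_t/2)W_{t-1}$.

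In particular, $\mu_t\ge\mu_{t-1}$ on placements that do not cut the request. So an algorithm can maintain the law $\mu_t$ while moving only when its own placement cuts the request. Its expected cost is at most $(n+1)\sum_th_t$.

Now consider a path of placements that, whenever it cuts a request, jumps to the placement in which the offline solution served that request. Its total length is at most the offline migration cost. A jump of length zero occurs only when the offline solution pays for the request. So the number of jumps and their total length are each at most OPT.

This path contributes at least $(8n^2)^{-\mathrm{OPT}}$ to the final weight. Hence $\sum_th_t\le2\ln(8n^2)\,\mathrm{OPT}$. ∎

### (b) The lower bound

We construct items whose exact packings form a code of constant rate and constant relative distance. The adversary then reveals a random codeword one bit at a time.

**The code.** Take the union of 18 independent uniform perfect matchings between two sets of $\ell/2$ nodes. Let $a_e\in\{1,\dots,18\}$ be the index of the matching containing edge $e$. For $s\le\ell/4$, the probability that some $s$ nodes span at least $3s/2$ edges is at most
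$$\binom{\ell}{s}\,2^{18s}\,(4s/\ell)^{3s/2}.$$
For a small constant $c>0$ and all $s\le c\ell$, this is at most $4^{-s}$. So we can fix a multigraph with no such set of size $1\le s\le c\ell$.

The *profile* of an orientation lists, for each node $x$, the sum $b_x\in\{0,\dots,171\}$ of $a_e$ over its incoming edges. Some profile $b$ is shared by a set $\mathcal X$ of at least $2^{9\ell}/172^\ell\ge2^\ell$ orientations.

Consider the edges on which two distinct members of $\mathcal X$ differ. At every node they touch, a signed sum of distinct positive integers vanishes, so there are at least three such edges at that node. They therefore touch more than $c\ell$ nodes, and there are more than $c\ell$ of them.

**The items.** By the Bose–Chowla theorem [17], there are integers $0\le\alpha_e\le O(\ell^{18})$ such that a multiset of 18 edges is determined by the sum of its $\alpha_e$. Let $N=\lfloor k/72\rfloor$. Split $V$ into the following items:

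- for each edge $e$, a *light* item of size $N+400\alpha_e$ and a *heavy* item of size $N+400\alpha_e+a_e$;
- for each node $x$, an *anchor* of size $k-18N-400\sum_{e\ni x}\alpha_e-b_x$.

The sizes sum to $k\ell$. Choose $C$ so large that $18(400\max_e\alpha_e+18)<N$.

Consider a balanced placement that splits no item. Anchors are larger than $k/2$, so each server holds exactly one anchor $x$. It is then filled by exactly 18 edge items. Their heavy increments sum to less than 400, so their $\alpha$-values sum to $\sum_{e\ni x}\alpha_e$ and their increments sum to $b_x$. Thus the server holds one item of each edge at $x$.

Orienting each edge towards the anchor that has its heavy item gives a member of $\mathcal X$. Conversely, every member of $\mathcal X$ gives such a placement.

Placements of distinct members of $\mathcal X$ are at distance $\Omega(n)$. Indeed, for each of the more than $c\ell$ differing edges, either the heavy item or its former anchor must move. An anchor is counted at most 18 times, and every item has size at least $N$.

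**The requests.** A phase draws $X\in\mathcal X$ uniformly and has stages $i=0,\dots,9\ell$. In stage $i$, take a spanning tree of every item. For each of the first $i$ edges, join its heavy item to the anchor prescribed by $X$. Request all edges of this forest, in $n$ rounds. The offline solution pays at most $n$ per phase, by moving to a placement of $X$ beforehand.

Fix a deterministic algorithm. In stage $i$, either it pays at least $n$, or some round is free. In a free round its placement represents a member of $\mathcal X$ that agrees with $X$ on the first $i$ edges. Regard that member's orientation of edge $i+1$ as a guess, and guess arbitrarily if no round is free. A wrong guess forces cost $\Omega(n)$ in stages $i$ and $i+1$ together.

The conditional entropies of the $9\ell$ successive bits of $X$ sum to at least $\ell$ bits. By Fano's inequality and the concavity of binary entropy, the expected number of wrong guesses is $\Omega(\ell)$. So each phase costs the algorithm $\Omega(\ell n)$ in expectation. Repeating independent phases removes any additive constant, and Yao's principle completes the proof. ∎

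## 7. Open problems

We have not optimized the exponents, and for ring demands the specialized ratios of [5, 6] remain smaller. The main remaining questions are the optimal exponents, an efficient algorithm for Theorem 2, and the ratio for two servers without extra capacity. The last now lies between $\Omega(\log n)$ and $O(n\log n)$.
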